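\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\Int}{\operatorname{Int}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T^2}

\begin{document}

\title{Orientable 3-manifolds that admit dominated splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Burago and Ivanov, no diffeomorphism of the 3-sphere is partially hyperbolic with three invariant bundles. We settle two questions about splittings $E^{cs}\oplus E^u$ into two bundles. (1) Which closed orientable 3-manifolds carry such a diffeomorphism? All of them do, the 3-sphere included. (2) Is $E^u$ always transverse to a foliation? No: this fails for a $C^1$-open set of diffeomorphisms on each of these manifolds. The examples are made by attaching repelling solid tori to the basin of an attractor.
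\end{abstract}

\section{Introduction}
\label{s:1}

Partial hyperbolicity was introduced in the 1970s as a weakening of the Anosov condition. In dimension three it has a strong form, with three invariant line bundles $E^s\oplus E^c\oplus E^u$, and a general form, with two bundles. The strong form is known to restrict the topology of the manifold. This paper is about the general form, which is also called weak partial hyperbolicity.

Background material is collected in Section \ref{s:2}. To state the results we need two definitions.

\begin{definition}
Let $f$ be a diffeomorphism of a 3-manifold $M$. A {\em partially hyperbolic splitting} over a compact invariant set $\Gamma$ is a continuous $Df$-invariant splitting $T_\Gamma M=E\oplus F$, with $\dim E=2$ and $\dim F=1$, such that for some $N\ge1$ and all $q\in\Gamma$,
\begin{equation}
\label{e:ph}
\|Df^N|E_q\|\le \tfrac12\|Df^N|F_q\|,\qquad \|Df^N|F_q\|\ge 2 .
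\end{equation}
The first inequality says that the splitting is {\em dominated}. The bundles $E$ and $F$ are usually denoted $E^{cs}$ and $E^u$. When $\Gamma=M$ we call $f$ {\em partially hyperbolic}. Following \cite{P2}, such an $f$ is {\em almost dynamically coherent} if some codimension one foliation is transverse to $F$.
\end{definition}

\begin{theorem}
\label{t:1}
Every closed connected orientable 3-manifold, in particular $S^3$, admits a $C^\infty$ partially hyperbolic diffeomorphism $f$.

Moreover, $f$ can be chosen $\Omega$-stable and isotopic to the identity.
\end{theorem}

Theorem \ref{t:1} comes from a result on Dehn filling. Let $X$ be the interior of a compact 3-manifold whose boundary consists of tori. Let $f$ be a smooth diffeomorphism of $X$ having an attractor with basin $X$, and suppose that this attractor has a partially hyperbolic splitting. Then $E$ extends canonically to an invariant plane field on $X$ (Section \ref{s:2}). We call $(X,f)$ an {\em attracting block} if in addition $E=\ker\alpha$ for a continuous 1-form $\alpha$ such that $f^*\alpha$ is a positive multiple of $\alpha$.

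\begin{definition}
Let $T=(\R/\Z)^2$, with coordinates $(x,\theta)$. An end of an attracting block is {\em fillable} if it has a neighborhood $T\times(-\infty,0]$ on which $f^{-1}(m,t)=(m,t-1)$ and the following hold.

(a) There is a constant $c>0$ such that $\alpha(\partial_\theta+c\,\partial_t)>0$ everywhere.

(b) There are points $m_+,m_-\in T$ such that $\pm\alpha(\partial_t)>0$ along $\{m_\pm\}\times(-\infty,0]$.

\noindent The {\em slope} of the end is the isotopy class of the circles $x=\text{const}$.
\end{definition}

\begin{theorem}
\label{t:2}
Suppose all ends of an attracting block $(X,f)$ are fillable, and let $M$ be the Dehn filling of $X$ along their slopes. Then $f$ extends to a smooth partially hyperbolic diffeomorphism of $M$. The core of each added solid torus is a repeller, made of a hyperbolic source, a hyperbolic saddle and two arcs running from the source to the saddle.
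\end{theorem}

\begin{corollary}
Every diffeomorphism sufficiently $C^1$-close to the $f$ constructed for Theorem \ref{t:1} is partially hyperbolic, but is not almost dynamically coherent.
\end{corollary}

\subsection*{Motivations and earlier work}

\subsubsection*{From the topology of partially hyperbolic systems}
Brin, Burago and Ivanov \cite{BBI} observed that a foliation transverse to $E^u$ has no Reeb component. Burago and Ivanov \cite{BI} then constructed such a foliation whenever there are three invariant line bundles, suitably oriented. Together with Novikov's theorem, this excludes the strong form of partial hyperbolicity from $S^3$, from $S^2\times S^1$, and from the identity isotopy class of $T^3$.

With two bundles, the same conclusions follow as soon as there is a transverse foliation. Potrie asked whether there always is one \cite[Question 5.0.10]{P1}. The problem is emphasized again in \cite{P2} and in \cite[Section 6]{HP}. He also asked in \cite{P1} whether some 3-manifold admits the general form but not the strong form. The Corollary answers the first question negatively, and Theorem \ref{t:1} answers the second positively. As far as we know, no diffeomorphism of $S^3$ with a dominated splitting was known before.

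One reason for the interest in these questions is that robustly transitive diffeomorphisms of 3-manifolds are partially hyperbolic, up to taking the inverse \cite{DPU}. Our examples have sources, so they are not transitive, and we make no claim about robust transitivity.

\subsubsection*{From pairs of attractors and repellers}
Jiang, Ni and Wang \cite{JNW} obtained diffeomorphisms of lens spaces by fitting together an attracting and a repelling solid torus, each containing a solenoid. They then studied the global map by comparing the invariant foliations of the two pieces on a fundamental domain between them. In their examples an Euler characteristic prevents the two plane fields from being transverse.

Our examples have a similar structure, with a link complement as the attracting piece. The repelling solid tori now contribute a line field, and the main point is that the gluing can be chosen to make this line field transverse to the plane field of the attractor. Gluings that put invariant bundles in a prescribed relative position go back to Franks and Robinson \cite{FR} and to Franks and Williams \cite{FW}. The latter use the suspension of Smale's derived-from-Anosov (DA) map \cite{Sm}, as we do. Related transversality criteria for partial hyperbolicity appear in \cite{BGHP} and \cite{Ha}.

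\subsubsection*{From the Seifert conjecture}
An unstable foliation has no closed leaf. Any example on $S^3$ therefore gives a continuous counterexample to the Seifert conjecture. This suggests imitating Schweitzer \cite{Sc}, who used two parallel punctured tori carrying Denjoy flows in opposite directions. In our attracting block their role is played by two DA attractors. We tilt the dynamics near them by a shear of the kind introduced by Rodriguez Hertz, Rodriguez Hertz and Ures \cite{HHU} on $T^3$.

\subsection*{Plan of the paper}
Section \ref{s:2} states the results that we quote. Theorem \ref{t:2} is proved in Section \ref{s:3}, Theorem \ref{t:1} in Section \ref{s:4}, and the Corollary in Section \ref{s:5}. The heart of the argument is the choice of the gluing map in Lemmas \ref{l:2} and \ref{l:3}. Orientability is used to pass from $S^3$ to other manifolds by branched coverings, and we do not treat the non-orientable case.

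\section{Background from dynamics and from 3-manifold topology}
\label{s:2}

\subsection*{From dynamics}

Let $f$ be a diffeomorphism of $M$, and let $\Delta$ be either $M$ or a compact invariant subset. A set $A\subset\Delta$ is an {\em attractor} of $f|\Delta$ if it has a compact neighborhood $U$ in $\Delta$ with $f(U)\subset\Int_\Delta U$ and $A=\bigcap_{n\ge0}f^n(U)$. We do not require transitivity. The {\em basin} of $A$ is $\bigcup_{n\ge0}f^{-n}(U)$. A {\em repeller} is an attractor of the inverse map.

If $\Delta$ is compact, the complement $R$ of the basin of $A$ is a repeller with basin $\Delta-A$, called the {\em dual repeller}. The number of points of an orbit lying outside a given neighborhood of $A\cup R$ is then bounded independently of the orbit.

\medskip
{\sc Extension of Dominated Bundles.} Suppose an attractor $A$ has a partially hyperbolic splitting $E\oplus F$. Then $E$ extends to a continuous invariant plane field on the basin, characterized as follows. If $q$ is in the basin and $P_n\subset T_{f^n(q)}M$ are planes all of whose accumulation planes are transverse to $F$, then
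\begin{equation}
\label{e:lim}
E_q=\lim_{n\to\infty}Df^{-n}(P_n).
\end{equation}
In the same way, the bundle $F$ of a repeller extends to its basin, as the limit of forward images of lines whose accumulation lines are transverse to $E$.

This is the usual cone field argument \cite[Appendix B]{BDV}. One extends the splitting continuously near $A$ and considers the planes that are graphs of linear maps $E\to F$ of norm at most $1$. Close to $A$, the map $Df^{-N}$ sends this family into itself and contracts it, so there is a unique invariant section.

\medskip
{\sc $\Omega$-Stability Theorem.} If the chain recurrent set of a diffeomorphism of a closed manifold is hyperbolic, then the diffeomorphism satisfies Axiom A and has no cycles \cite{FS}. Hence it is $\Omega$-stable, by Smale's theorem.

We recall that the chain recurrent set is contained in $A\cup R$ for every attractor $A$ with dual repeller $R$. Also, the restriction of $f$ to its chain recurrent set is again chain recurrent.

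\subsection*{From 3-manifold topology}

As in \cite{P2}, foliations have $C^1$ leaves tangent to a continuous distribution.

\medskip
{\sc The Figure-Eight Knot.} (See \cite[Chapter 5]{BZ}.) The figure-eight knot is the binding of an open book of $S^3$ whose page is a one-holed torus. Its monodromy is the product of a positive and a negative Dehn twist along two curves that meet once.

\medskip
{\sc Hilden--Lozano--Montesinos Theorem.} (\cite{HLM}) Every closed connected orientable 3-manifold is a finite covering of $S^3$ branched over the figure-eight knot.

\medskip
{\sc Novikov's Theorem.} (\cite{No}, and \cite{So} for low regularity.) If a transversely orientable foliation of a closed orientable 3-manifold has a null-homotopic closed transversal, then it has a Reeb component.

\medskip
{\sc Closed Leaf Lemma.} (\cite[Lemma 2.2]{BI}) A one-dimensional foliation transverse to a foliation with a Reeb component has a closed leaf.

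\medskip
Finally, a diffeomorphism of a solid torus that fixes the boundary pointwise is isotopic to the identity relative to the boundary. This standard fact follows by straightening a meridian disc and applying Cerf's theorem \cite{Ce}.

\section{Proof of Theorem \ref{t:2}}
\label{s:3}

We begin with the criterion that reduces partial hyperbolicity to transversality. It is of a familiar kind (compare \cite{BGHP,Ha}), and it will be used again in Section \ref{s:4}.

\begin{lemma}
\label{l:1}
Let $\Delta$ be a compact invariant set, $A$ an attractor of $f|\Delta$, and $R$ the dual repeller. Suppose both have partially hyperbolic splittings. Extend $E$ from $A$ to $\Delta-R$, and $F$ from $R$ to $\Delta-A$. If these extensions are transverse on $\Delta-(A\cup R)$, then together with the given splittings they form a partially hyperbolic splitting over $\Delta$.
\end{lemma}

\begin{proof}
We have an invariant splitting over all of $\Delta$. We first show that $E$ is continuous at the points of $R$. Take $N$ such that (\ref{e:ph}) holds on $A\cup R$. Let $U$ be a small compact neighborhood of $R$ in $\Delta$ with $f^{-1}(U)\subset\Int_\Delta U$. Extend $E|R$ to a continuous plane field $E'$ on $U$, transverse to $F$.

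A plane transverse to $F$ at $q\in U$ is the graph of a linear map $\ell:E'_q\to F_q$. Since $F$ is invariant, $Df^{-N}$ acts affinely on these maps. If $U$ is small enough, the image $\ell'$ of $\ell$ satisfies
\[
\|\ell'\|\le\tfrac34\|\ell\|+e(q),
\]
where $e$ is continuous and vanishes on $R$. Put $e_j=\max\{e(q):q\in f^{-jN}(U)\}$, so that $e_j\to0$.

The closure $D$ of $U-f^{-N}(U)$ is compact and misses $A\cup R$. By hypothesis, $E$ is represented on $D$ by maps of norm at most some constant $C$. On $f^{-kN}(D)$ it is therefore represented by maps of norm at most
\[
(3/4)^kC+\sum_{j<k}(3/4)^{k-1-j}e_j ,
\]
which tends to $0$ as $k\to\infty$. A point of $\Delta-R$ close to $R$ lies in $f^{-kN}(D)$ with $k$ large. So $E$ is continuous on $\Delta$. The same argument, with time reversed and lines in place of planes, shows that $F$ is continuous.

On a neighborhood of $A\cup R$, the inequalities (\ref{e:ph}) now hold with $2/3$ and $3/2$ in place of $1/2$ and $2$. Each orbit has a bounded number of points outside this neighborhood. Hence (\ref{e:ph}) holds on $\Delta$ for a large multiple of $N$.
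\end{proof}

\subsection*{The repelling solid torus}

Let $V=(\R/2\pi\Z)\times\R^2$, with coordinates $(\kappa,y,z)$ and core $K=\{y=z=0\}$. Let $f_0$ be the time-one map of the vector field
\[
Z_0=\sin\kappa\,\partial_\kappa+2y\,\partial_y+z\,\partial_z .
\]
Then $K$ is a repeller, with a source at $\kappa=0$ and a saddle at $\kappa=\pi$. The map $f_0$ expands $\partial_y$ by $e^2$, and it expands $\partial_\kappa$ and $\partial_z$ by at most $e$. Thus $K$ has a partially hyperbolic splitting, and the extension of its bundle $F$ to $V$ is spanned by $\partial_y$.

Every flow line in $V-K$ crosses the torus $T_0=\{y^2+z^2=1\}$ exactly once. So the flow identifies $V-K$ with $T_0\times\R$, in such a way that $Z_0=\partial_t$. On $T_0$ write $(y,z)=(\cos\varphi,\sin\varphi)$, and put
\[
S=-\cos\varphi\sin\kappa\,\partial_\kappa-\sin\varphi\,\partial_\varphi .
\]
Since $\partial_\varphi=-z\partial_y+y\partial_z$, we have $S+\cos\varphi\,Z_0=(1+\cos^2\varphi)\,\partial_y$ along $T_0$. The flow preserves $F$. Therefore
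\begin{equation}
\label{e:F}
F \text{ is spanned by } S+\cos\varphi\,\partial_t \text{ on } T_0\times\R .
\end{equation}

The field $S$ has four zeros, given by $\kappa,\varphi\in\{0,\pi\}$. They are its only recurrent points. Indeed $\cos\varphi$ increases strictly along orbits off the circles $\varphi=0,\pi$, and on these circles $S=\mp\sin\kappa\,\partial_\kappa$.

The next lemma makes $S$ almost parallel to the meridians, except on two sets that can be placed wherever we wish.

\begin{lemma}
\label{l:2}
Let $D_+,D_-\subset T$ be non-empty open sets and let $\varepsilon>0$. There are a diffeomorphism $\psi:T_0\to T$ and compact sets $B_+,B_-\subset T_0$ with the following properties.

{\rm(i)} $\psi$ sends the circles $\kappa=\text{\rm const}$ to curves isotopic to the circles $x=\text{\rm const}$.

{\rm(ii)} $\psi(B_\pm)\subset D_\pm$, and $B_\pm$ contains the two zeros of $S$ at which $\cos\varphi=\pm1$.

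{\rm(iii)} Outside $B_+\cup B_-$ we have $|dx(D\psi\,S)|<\varepsilon\, d\theta(D\psi\,S)$.
\end{lemma}

\begin{proof}
{\sc Step 1.} {\em A circle-valued function that increases along most of the flow.} Put
\[
c_0=\pi+\tfrac14,\qquad a=c_0+\tfrac12\cos\kappa,\qquad \sigma=\cos\varphi\sin\kappa,
\]
and define $\tau=\kappa+a\cos\varphi\in\R/2\pi\Z$. We have $\partial\tau/\partial\kappa=1-\sigma/2>0$. So $(\tau,\varphi)$ are coordinates on $T_0$, and the circles $\tau=\text{const}$ are isotopic to the circles $\kappa=\text{const}$. Direct computation gives
\[
S\tau=a\sin^2\varphi-\sigma(1-\sigma/2).
\]

Let $C=\{S\tau\le0\}$, which contains the zeros of $S$. On $C$ we have $\sigma\ge0$ and $a\sin^2\varphi\le1/2$. Since $a>1$, it follows that $\cos\varphi\ne0$ on $C$. It also follows that the function $\nu=a(1-|\cos\varphi|)$ takes values in $[0,1/2]$ there. Split $C$ into the compact sets $C_\pm=C\cap\{\pm\cos\varphi>0\}$.

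On $C_+$ we can take $\kappa\in[0,\pi]$, and then
\[
\tau=c_0+(\kappa+\tfrac12\cos\kappa)-\nu\ \in\ [c_0,\ c_0+\pi-\tfrac12].
\]
On $C_-$ we can take $\kappa\in[\pi,2\pi]$, and then
\[
\tau=-c_0+(\kappa-\tfrac12\cos\kappa)+\nu\ \in\ [-c_0+\pi+\tfrac12,\ -c_0+2\pi].
\]
Modulo $2\pi$ the second arc is $[c_0+\pi,\ c_0+2\pi-\frac12]$, so the two arcs are disjoint.

Enlarge them slightly to disjoint closed arcs $J_+$ and $J_-$. Choose compact neighborhoods $B_\pm$ of $C_\pm$ inside $\{\tau\in J_\pm,\ \pm\cos\varphi>0\}$. Choose a smooth function $p>0$ on $T_0$ that equals $S\tau$ outside $B_+\cup B_-$. In the coordinates $(\tau,\varphi)$, define
\[
S'=p\,\partial_\tau-\sin\varphi\,\partial_\varphi .
\]
Then $S'=S$ outside $B_+\cup B_-$.

\smallskip
{\sc Step 2.} {\em Squeezing $B_\pm$ across the flow.} Pick points $(x_\pm,\theta_\pm)\in D_\pm$ with $x_+\ne x_-$. Pick $\delta>0$ such that $D_\pm$ contains the square $|x-x_\pm|\le2\delta$, $|\theta-\theta_\pm|\le2\delta$.

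Since $p>0$, every orbit of $S'$ crosses the annulus $\{\tau\in J_+\}$ from one boundary circle to the other. Projection along the orbits to the first circle is a smooth first integral of $S'$ on this annulus. The segment $\varphi=\pi$ is an orbit that misses $B_+$, so the projection of $B_+$ is a proper compact subset of the circle. An orientation preserving diffeomorphism $\R/2\pi\Z\to\R/\Z$ can therefore carry it into the $\delta$-neighborhood of $\theta_+$. We do the same over $J_-$, using the segment $\varphi=0$.

The space of orientation preserving diffeomorphisms between two circles is connected, so we can interpolate over the two remaining arcs. This gives a smooth map $\vartheta:T_0\to\R/\Z$ that restricts to a diffeomorphism on each circle $\tau=\text{const}$ and satisfies
\[
S'\vartheta=0\ \text{ for }\tau\in J_+\cup J_-,\qquad |\vartheta-\theta_\pm|<\delta\ \text{ on }B_\pm .
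\]

{\sc Step 3.} {\em Twisting along the meridians.} Choose an orientation preserving diffeomorphism $\xi:\R/2\pi\Z\to\R/\Z$ such that $\xi(J_\pm)$ lies within $\delta$ of $x_\pm$ and has length less than $\varepsilon\delta$. Consider the continuous function
\[
\mu(\tau)=\frac{\xi'(\tau)}{\varepsilon}+\max_\varphi\frac{|S'\vartheta|}{p}(\tau,\varphi).
\]
Its integral over each of $J_\pm$ is less than $\delta$. Take a smooth function greater than $\mu$ with the same property. Increase it on the two complementary arcs, until its integral from the initial point of $J_\pm$ to the initial point of $J_\mp$ is an integer, for both signs. A suitable primitive is then a smooth map $\eta:\R/2\pi\Z\to\R/\Z$ with
\[
\eta'>\mu,\qquad \eta(J_\pm)\subset(-\delta,\delta).
\]

Define $\psi=(\xi(\tau),\ \vartheta+\eta(\tau))$. This is a diffeomorphism that sends the circles $\tau=\text{const}$ to the circles $x=\text{const}$, and it sends $B_\pm$ into $D_\pm$. Finally,
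\[
dx(D\psi\,S')=p\,\xi'>0,\qquad d\theta(D\psi\,S')=p\,\eta'+S'\vartheta>p\,\xi'/\varepsilon ,
\]
which proves (iii).
\end{proof}

Now fix a fillable end. The co-oriented plane field $E$ on it is invariant under $t\mapsto t-1$, and we extend it periodically to $T\times\R$.

\begin{lemma}
\label{l:3}
There is a diffeomorphism $\Phi:T_0\times\R\to T\times\R$ of the form
\[
\Phi(m,t)=(\psi(m),\ t+G(m)),
\]
with $\psi$ as in Lemma \ref{l:2}{\rm(i)}, such that $D\Phi(F)$ is everywhere transverse to $E$.
\end{lemma}

\begin{proof}
For $m\in T$, let $P(m)$ be the set of vectors in $T_mT\oplus\R\partial_t$ that are positively transverse to $E$ at $(m,t)$ for every $t$. It is a convex cone. By periodicity only $t\in[0,1]$ matters, so the union $P$ of these cones is open.

By (a) and compactness, there is $\varepsilon>0$ such that $\partial_\theta+k\,\partial_x+c\,\partial_t\in P(m)$ for all $m$ and all $|k|\le\varepsilon$. By (b), the open sets $D_\pm=\{m:\pm\partial_t\in P(m)\}$ are not empty. Apply Lemma \ref{l:2} to these data.

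At each point of $T_0$ there is a number $b$ such that
\begin{equation}
\label{e:b}
D\psi\,S+b\,\partial_t\in P .
\end{equation}
Outside $B_+\cup B_-$, take $b=c\,d\theta(D\psi\,S)$ and use (iii). On $B_\pm$, take $\pm b$ large and use (ii). At a zero of $S$, (ii) shows that $b=\cos\varphi$ will do. Condition (\ref{e:b}) is open, and it is convex in $b$. A partition of unity therefore gives a smooth function $b$ on $T_0$ that satisfies (\ref{e:b}) and for which $\omega=b-\cos\varphi$ vanishes at the four zeros.

Let $S^r$ be the flow of $S$. By the Poincar\'e recurrence theorem, its invariant probability measures are supported on the zeros of $S$. So $\omega$ has integral zero for all of them, and hence the time averages of $\omega$ tend to zero uniformly. For $L>0$ put
\[
G=-\frac1L\int_0^L(L-r)\,\omega\circ S^r\,dr .
\]
Integration by parts gives
\[
SG=\omega-\frac1L\int_0^L\omega\circ S^r\,dr .
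\]
For large $L$, the function $\cos\varphi+SG$ is thus as close to $b$ as we like. Then
\[
D\Phi(S+\cos\varphi\,\partial_t)=D\psi\,S+(\cos\varphi+SG)\,\partial_t
\]
lies in $P$, and the lemma follows from (\ref{e:F}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
For each end of $X$ take the map $\Phi$ of Lemma \ref{l:3}. The set $K\cup\Phi^{-1}(T\times(-\infty,0))$ is an open solid torus around $K$ in $V$. Glue it to the end by $\Phi$. Its meridians are the circles $\kappa=\text{const}$, so by Lemma \ref{l:2}(i) the resulting closed manifold is the required Dehn filling $M$.

Since $\Phi$ commutes with translation in $t$, the map $f$ extends smoothly over the cores by $f_0$. The attractor of the block is an attractor in $M$, and its dual repeller is the union of the cores. By Lemma \ref{l:3}, the extended bundles $E$ and $F$ are transverse in a punctured neighborhood of the cores. Every orbit outside the attractor and the cores enters this neighborhood, and both bundles are invariant. So Lemma \ref{l:1} applies with $\Delta=M$.
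\end{proof}

\section{Proof of Theorem \ref{t:1}}
\label{s:4}

Most of this section is devoted to the following statement.

\medskip
{\bf Claim.} {\em The complement $X$ of the figure-eight knot carries a diffeomorphism $f$, isotopic to the identity, that makes it an attracting block. Its end is fillable, with the meridian as slope. The chain recurrent set of the restriction of $f$ to the attractor is hyperbolic.}

\subsection*{The map on the fiber}

Let $\mathsf A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $\TT=\R^2/\Z^2$. Its eigenvalues are $\lambda>2$ and $1/\lambda$. Take linear coordinates $(s,u)$ in which $\mathsf A(s,u)=(s/\lambda,\lambda u)$, scaled so that the square $|s|,|u|\le10$ embeds in $\TT$. The forms $ds,du$ and the field $\partial_u$ are defined on the whole torus.

Choose an odd diffeomorphism $\gamma$ of $\R$ with $0<\gamma'\le2$ such that
\begin{gather*}
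\gamma(s)=2s\ \text{ near }0,\qquad \gamma(s)>s\ \text{ for }0<s\le1,\\
\gamma'(s)<1\ \text{ for }s\ge1,\qquad \gamma(s)=s/\lambda\ \text{ for }s\ge9 .
\end{gather*}
Choose a smooth $\beta:\R\to[0,1]$ that equals $1$ for $|u|\le1/\lambda$ and $0$ for $|u|\ge1$. Define the DA map $g$ by
\[
g(s,u)=\bigl(\beta(u)\gamma(s)+(1-\beta(u))\,s/\lambda,\ \lambda u\bigr)\quad\text{for }|s|\le10,\ |u|\le1,
\]
and by $g=\mathsf A$ elsewhere. Then $g(s,u)=(2s,\lambda u)$ near $0$, and
\[
g^*du=\lambda\,du,\qquad g^*ds=j\,ds+k\,du,
\]
where $j$ and $k$ are functions and $0<j\le2$.

Let $\Sigma$ be the square $|s|,|u|\le1$. On $\Sigma$ we have $g^{-1}(s,u)=(\gamma^{-1}(s),u/\lambda)$. So $g^{-1}(\Sigma)\subset\Int\Sigma$, and the sets $g^{-n}(\Sigma)$ shrink to $0$. Outside $\Int\Sigma$ we have $j<1$. Hence the maximal invariant set of $g$ in $\TT-\Int\Sigma$ is hyperbolic, with stable bundle $\ker du$.

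Fix $\delta>0$ with $\delta\max|k|<\lambda-2$, and consider the cone of covectors
\[
Q=\{a_s\,ds+a_u\,du:\ |a_s|\le\delta a_u\}.
\]
The formulas above show that $g^*$ maps $Q-\{0\}$ into $\Int Q$, at every point of $\TT$.

Next we perturb $g$. Let $Y=\chi\,\partial_u$, where $\chi\ge0$ is smooth, vanishes on $g^{-1}(\Sigma)$ and equals $1$ outside $\Sigma$. Write $Y^r$ for the flow of $Y$. Let $v:[0,1]\to[0,1]$ be a smooth function that equals $0$ near $0$ and $1$, equals $1$ near $1/2$, and satisfies
\[
v'\ge0\ \text{ on }[0,\tfrac12],\qquad v'\le0\ \text{ on }[\tfrac12,1],\qquad v'(\tfrac14)>0>v'(\tfrac34).
\]
Put $g_\theta=g\circ Y^{\varepsilon v(\theta)}$. Then $g_\theta^{-1}=g^{-1}$ on $\Sigma$. So the maximal invariant set of $g_\theta$ in $\TT-\Int\Sigma$ is
\[
\Lambda_\theta=\TT-\bigcup_{n\ge0}g_\theta^n(\Sigma).
\]
Strict cone conditions and hyperbolicity persist under $C^1$-small perturbations. We fix $\varepsilon>0$ so small that for all $\theta$:

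\smallskip
(1) $g_\theta^*$ maps $Q-\{0\}$ into $\Int Q$;

(2) $\Lambda_\theta$ is hyperbolic for $g_\theta$, with a one-dimensional unstable bundle on which $du$ does not vanish.

\subsection*{The attracting block}

Let $X$ be the mapping torus
\[
X=(\TT-\{0\})\times[0,1]\,/\,(w,1)\sim(g(w),0).
\]
We call the surfaces $\theta=\text{const}$ {\em pages}. Let $W$ be the suspension field, which is $\partial/\partial\theta$ in the coordinates $(w,\theta)$.

Choose a smooth function $H$ on $\R/\Z$, with $|H|\le1/2$, whose zeros are exactly $0,\frac14,\frac12,\frac34$. We require that $H'<0$ at $\frac14$ and $\frac34$, and that $\exp H'\ge2\max_\theta\|Dg_\theta\|$ at $0$ and $\frac12$. Let $h$ be the time-one map of $\dot\theta=H(\theta)$, and define
\[
f(w,\theta)=(g_\theta(w),\ h(\theta)).
\]
Since $g_\theta=g$ for $\theta$ near $0$ and $1$, this is a smooth diffeomorphism of $X$. Deforming $\varepsilon$ and $H$ to zero joins $f$ to the time-one map of $W$. So $f$ is isotopic to the identity.

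Near the puncture write $w=(2^r\cos2\pi x,\ \lambda^r\sin2\pi x)$ in the coordinates $(s,u)$. The gluing becomes $(x,r,\theta+1)\sim(x,r+1,\theta)$. Hence $x,\theta\in\R/\Z$ and $\rho=r+\theta$ are coordinates on the end of $X$. On this end, $f$ is the time-one map of
\[
Z=(\log2)\,s\,\partial_s+(\log\lambda)\,u\,\partial_u+H(\theta)\,W .
\]
In the coordinates $(x,\theta,\rho)$ we have $W=\partial_\theta+\partial_\rho$ and $Z=(1+H)\,\partial_\rho+H\,\partial_\theta$. Therefore
\begin{equation}
\label{e:W}
Z\rho\ge\tfrac12,\qquad (1+H)\,W=\partial_\theta+Z .
\end{equation}

Fix a very negative $\rho_0$ and identify $T$ with the torus $\{\rho=\rho_0\}$. By (\ref{e:W}), the flow of $Z$ identifies $\{\rho\le\rho_0\}$ with $T\times(-\infty,0]$, so that $Z=\partial_t$ and $f^{-1}(m,t)=(m,t-1)$.

The compact set $X-\{\rho<\rho_0\}$ is mapped by $f$ into its interior, and every forward orbit enters it. It therefore defines an attractor $\Gamma$ with basin $X$. For $\theta=0,\frac14,\frac12,\frac34$, the page at $\theta$ is invariant and meets $\Gamma$ in $\Lambda_\theta$. Regarding $\Lambda_\theta$ as a subset of that page, put
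\[
A=\Lambda_{1/4}\cup\Lambda_{3/4},\qquad R=\Lambda_0\cup\Lambda_{1/2}.
\]
Then $A$ is an attractor of $f$ with basin $\{\theta\ne0,\frac12\}$, and $R$ is its dual repeller in $\Gamma$.

Along $A$ the derivative of $f$ is triangular. It is hyperbolic on the pages by (2), and it contracts the normal direction. So $A$ is hyperbolic, with a two-dimensional stable bundle $E$ and a one-dimensional unstable bundle $F$ tangent to the pages. In particular this splitting is partially hyperbolic.

Near the pages $\theta=0,\frac12$ the map $f$ is a product. So $R$ is hyperbolic too. By the choice of $H$, it has the partially hyperbolic splitting $E=\ker d\theta$, $F=\R W$.

\begin{lemma}
\label{l:4}
On $\{0<\theta<\frac12\}$, the extension of $E$ from $A$ is at each point the kernel of a covector $a+b\,d\theta$ with $a\in Q-\{0\}$ and $b>0$. The same holds on $\{\frac12<\theta<1\}$ with $-Q$ in place of $Q$.
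\end{lemma}

\begin{proof}
Put $w'=Y^{\varepsilon v(\theta)}(w)$. For a covector $a+b\,d\theta$ at $f(w,\theta)$, where $a$ is a combination of $ds$ and $du$, we have
\begin{equation}
\label{e:pull}
f^*(a+b\,d\theta)=g_\theta^*a+\Bigl(b\,h'(\theta)+\varepsilon\,v'(\theta)\,\chi(w')\,(g^*a)(\partial_u)\Bigr)d\theta .
\end{equation}
Suppose $0<\theta<\frac12$. Then $v'\ge0$, and $(g^*a)(\partial_u)>0$ for $a\in Q-\{0\}$. By (1) and (\ref{e:pull}), $f^*$ preserves the closed cone
\[
\mathcal C=\{a+b\,d\theta:\ a\in Q,\ b\ge0\}.
\]
Within $\mathcal C$ it also preserves each of the conditions $a\ne0$ and $b>0$.

By (2), the planes $\ker du$ are transverse to $F$ along $\Lambda_{1/4}$, so they may be used in (\ref{e:lim}). Since $du\in\mathcal C$, the plane $E$ is the kernel of a non-zero element of $\mathcal C$ at each point of $\{0<\theta<\frac12\}$.

Let $q$ be such a point and let $n$ be large. The points $f^{n-1}(q)$ and $f^n(q)$ are close to $\Lambda_{1/4}$, where $E$ is transverse to the page. So the element of $\mathcal C$ that defines $E$ at $f^n(q)$ has $a\ne0$. At $f^{n-1}(q)=(w,\theta)$ we have $v'(\theta)>0$ and $\chi(w)=1$. Then $\chi(w')>0$, since a flow preserves the complement of its zero set. By (\ref{e:pull}), the pulled back covector at $f^{n-1}(q)$ has $a\ne0$ and $b>0$. Pulling back further to $q$ proves the first assertion.

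For $\frac12<\theta<1$, both $v'$ and $a$ change sign, and the argument is the same.
\end{proof}

\begin{proof}[Proof of the Claim]
{\sc Step 1.} {\em The block.} Near $R$ the line field $\R W$ is invariant, so it is the extension of $F$ from $R$. By Lemma \ref{l:4} it is transverse to the extension of $E$ from $A$. By invariance, the two extensions are transverse on all of $\Gamma-(A\cup R)$. Lemma \ref{l:1} gives a partially hyperbolic splitting over $\Gamma$. The chain recurrent set of $f|\Gamma$ lies in the hyperbolic set $A\cup R$.

Now extend $E$ from $\Gamma$ to $X$. By (\ref{e:lim}), this plane field is the one in Lemma \ref{l:4} on the basin of $A$, and it is $\ker d\theta$ on the pages $\theta=0,\frac12$. So $W$ is transverse to $E$ everywhere, and we define $\alpha$ by $\ker\alpha=E$ and $\alpha(W)=1$. The form $f^*\alpha$ is a nowhere zero multiple of $\alpha$. The factor is positive on the page $\theta=0$, and hence on the connected manifold $X$. Thus $(X,f)$ is an attracting block.

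\smallskip
{\sc Step 2.} {\em The end is fillable.} In the coordinates $(w,\theta)$ the flow of $Z$ is a product, so it sends $W$ to positive multiples of $W$. By (\ref{e:W}), $W$ is a positive multiple of $\partial_\theta+\partial_t$ along $T$. The same is then true on all of $T\times(-\infty,0]$. This gives (a), with $c=1$.

On the page $\theta=\frac14$ we have $H=0$, and $\alpha(\partial_u)>0$ by Lemma \ref{l:4}. Near the puncture, the two halves of the $u$-axis in this page are flow lines of $Z$. Along them $\partial_t=Z=(\log\lambda)\,u\,\partial_u$. So $\alpha(\partial_t)$ is positive on one and negative on the other. This gives (b).

\smallskip
{\sc Step 3.} {\em The slope is the meridian.} Consider the mapping torus of $g$ on the closed torus, and let $O$ be the circle through the fixed point $0$. The circle $x=\frac14$ in $T$ is the push-off of $O$ in the direction $\partial_u$. The linear isotopy from $g$ to $\mathsf A$ fixes $0$ and this direction. So we may replace $g$ by $\mathsf A$.

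In the standard basis,
\[
\mathsf A=\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]
The two factors are linearly isotopic, fixing $0$, to Dehn twists of opposite signs along two curves that meet once, both twists being the identity near $0$. For the product of these twists, the complement of $O$ is the figure-eight complement. The meridian of the knot is the push-off of $O$ in a constant direction.

During the isotopy, the derivative at $0$ is $\left(\begin{smallmatrix}1&r\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\r&1\end{smallmatrix}\right)$ with $0\le r\le1$. All these matrices preserve the open positive quadrant. So throughout the isotopy there is a push-off of $O$ with directions in this quadrant, and it is unique up to homotopy. The quadrant contains one of the directions $\pm\partial_u$, and these two give parallel push-offs. Hence $X$ is the figure-eight complement, and the slope of its end is the meridian.
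\end{proof}

The Claim and Theorem \ref{t:2} already give a partially hyperbolic diffeomorphism of $S^3$.

\subsection*{Passing to an arbitrary manifold}

Let $M$ be closed, connected and orientable. By the Hilden--Lozano--Montesinos Theorem, there is a link in $M$ whose complement $\widetilde X$ is a finite covering of $X$. Each meridian of this link covers a meridian of the figure-eight knot.

Since $f$ is isotopic to the identity, it has a lift $\tilde f$ to $\widetilde X$ that is isotopic to the identity. The attractor, its splitting and the form $\alpha$ all lift. So $\tilde f$ and its positive powers make $\widetilde X$ an attracting block.

Each end of $\widetilde X$ has a neighborhood $\widetilde T\times(-\infty,0]$, where $\widetilde T\to T$ is a finite covering. The map $\tilde f$ preserves this end. There $\tilde f^{-1}$ is the translation $t\mapsto t-1$ composed with a deck transformation of $\widetilde T$. Choose $n\ge1$ divisible by the orders of these deck transformations. Then $\tilde f^{-n}$ is the translation $t\mapsto t-n$ on every end.

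The field $\partial_\theta$ lifts to a linear field on $\widetilde T$ with closed orbits. So $\widetilde T$ has linear coordinates $(x',\theta')\in(\R/\Z)^2$ in which the lift is $\frac1l\partial_{\theta'}$, for some integer $l\ge1$. With $t'=t/n$, condition (a) holds for $c=l/n$. Condition (b) holds at any lifts of $m_\pm$. Thus all ends of $(\widetilde X,\tilde f^n)$ are fillable, and their slopes are the meridians of the link. By Theorem \ref{t:2}, $\tilde f^n$ extends to a smooth partially hyperbolic diffeomorphism of $M$, which we again call $f$.

The chain recurrent set of $f$ is contained in the union of the lift of $A\cup R$ and the fixed points on the cores. This set is hyperbolic, so $f$ is $\Omega$-stable.

Finally, let $M_0$ be the complement of an open tubular neighborhood of the link. Since $\tilde f^n$ is isotopic to the identity of $\widetilde X$, the embedding $f|M_0$ is isotopic to the inclusion. By isotopy extension, $f$ is isotopic to a diffeomorphism that fixes $M_0$ pointwise. The rest of $M$ consists of solid tori, so $f$ is isotopic to the identity by the last fact in Section \ref{s:2}. This proves Theorem \ref{t:1}. \qed

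\section{Proof of the Corollary}
\label{s:5}

Let $f:M\to M$ be the diffeomorphism just constructed. The form $\alpha$ orients $F$ off the cores. Every loop in $M$ can be pushed off the cores, so $F$ is orientable.

\begin{lemma}
\label{l:5}
There is a smooth closed curve in $M$ that is transverse to $E$ and null-homotopic.
\end{lemma}

\begin{proof}
Work in one of the fillable ends, and fix $t_0<-c$. Start at $(m_-,t_0)$ and follow $\partial_\theta+c\,\partial_t$ for time one, arriving at $(m_-,t_0+c)$. Then follow $-\partial_t$ back to the starting point. By (a) and (b), $\alpha$ is positive along both arcs. Positivity of $\alpha$ is an open and convex condition, so we can round the two corners and keep it. The resulting curve is homotopic to a circle $x=\text{const}$, which bounds a meridian disc in $M$.
\end{proof}

Partial hyperbolicity is $C^1$-open, and the bundles depend continuously on the map \cite[Appendix B]{BDV}. So every $f_1$ sufficiently $C^1$-close to $f$ has a partially hyperbolic splitting $E_1\oplus F_1$, with $F_1$ orientable and with $E_1$ transverse to the curve of Lemma \ref{l:5}.

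Suppose a foliation $\mathcal F$ is transverse to $F_1$. The foliations $f_1^{-n}(\mathcal F)$ are also transverse to $F_1$, and by domination their tangent planes converge uniformly to $E_1$. For large $n$, the curve of Lemma \ref{l:5} is therefore a null-homotopic closed transversal to $f_1^{-n}(\mathcal F)$. By Novikov's Theorem this foliation has a Reeb component.

By the Closed Leaf Lemma, the unstable foliation of $f_1$, which is tangent to $F_1$, then has a closed leaf. The backward iterates of this leaf are arbitrarily short closed curves tangent to the continuous line field $F_1$, which is impossible. Hence $f_1$ is not almost dynamically coherent. \qed

\end{document}
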